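# Algebraic Solutions of Finite-Dimensional Lie Equations and Mixed Shimura Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the transitive finite-dimensional $\mathcal D$-groupoids whose algebraic solutions are Zariski dense, with no hypothesis on the Lie algebra, the dimension or the singularities. Up to isogeny, the bundle of adapted frames is a principal bundle $\Gamma\backslash\Omega$ over a variety of mixed Shimura type, where $\Omega$ is open in a complex Lie group and $\Gamma$ is arithmetic. The algebraic solutions are Hecke correspondences. We deduce this from a linear theorem. A flat connection, possibly irregular, that is preserved by a Zariski dense family of correspondences is, up to rank one twists, a dominant pullback of an automorphic connection.

*2020 Mathematics Subject Classification:* 12H05; 58H05; 14G35; 14D07.

## 1 Introduction

The classical transcendental functions satisfy two kinds of algebraic identities: addition theorems and modular equations. Both say that a Lie equation has algebraic solutions. The theorem of Weierstrass and Painlevé on addition theorems explains when *all* solutions are algebraic. For transitive finite-dimensional $\mathcal D$-groupoids with centerless Lie algebra, Arenas Tirado, Blázquez Sanz and Casale [3], building on [8], show that this happens exactly when the linearized equation has finite Galois group.

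Modular equations lie outside that theory. The Möbius pseudogroup, written in the coordinate $j$, has linearized Galois group $\mathrm{PSL}_2$, and yet its algebraic solutions are Zariski dense. We determine all finite-dimensional transitive Lie equations with this density property. The answer is the following principle.

*The algebraic solutions of such an equation can be dense only because of group laws, isogenies and Hecke correspondences, combined as they are on a mixed Shimura variety.*

More precisely, let $\mathcal G$ be a transitive finite-dimensional $\mathcal D$-groupoid with Lie algebra $\mathfrak g$ and dense algebraic solutions. Theorem 4.4 produces a variety $S=\Gamma\backslash\mathcal D$ of mixed Shimura type. This is a torus bundle over a family of abelian varieties over an arithmetic quotient of a Hermitian symmetric domain. It also produces a Lie group $G\supset\Gamma$ with Lie algebra $\mathfrak g$, acting transitively on the algebraic dual $\check{\mathcal D}$ of $\mathcal D$. The bundle of adapted frames of $\mathcal G$ is isogenous to
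$$\Gamma\backslash\{g\in G\mid g\cdot o\in\mathcal D\},$$
and the algebraic solutions are the Hecke transformations in $G$. Every such $S$ occurs (Proposition 4.2). When the algebraic solutions are not dense, the same description holds on their general orbit closures (Corollary 4.7).

The main work is a statement on linear equations, Theorem 3.9. If the correspondences preserving a flat connection $\mathcal V$ are Zariski dense, then on a finite cover
$$\mathcal V\cong\bigoplus_i L_i\otimes\Phi^*\mathcal W_i .$$
Here the $L_i$ have rank one, $\Phi$ is a dominant map to a variety of mixed Shimura type, and the $\mathcal W_i$ are automorphic. Neither semisimplicity nor regularity of $\mathcal V$ is assumed.

The closest earlier results start from a lattice or from a Hodge structure. Margulis [21] proved that an irreducible lattice of infinite index in its commensurator is arithmetic. This was applied to correspondences by S. Mochizuki [22] and by Clozel and Ullmo [12]. Baldi, Klingler and Ullmo [6, Corollary 3.24] proved that a pure integral variation of Hodge structure with a dense set of modular correspondences is of Shimura type. In Theorem 3.9 the lattice and the Hodge structure are conclusions, and the mixed case is included.

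On the differential side, Casale [11] classified the rational maps of $\mathbb P^1$ that solve a nontrivial Lie equation. He left open the case of correspondences preserving a singular structure. Lo Bianco, Pereira, Rousseau and Touzet [20] treated rational maps preserving a transversely projective foliation of codimension one. Schäfke and Singer [26] treated linear equations on the line that are compatible with a shift, a dilation or a Mahler operator.

**Remark 1.1.** Our passage from harmonic maps to integrality and Hodge structures follows the method of Simpson [27], Gromov–Schoen [18] and Corlette–Simpson [13]. Lemma 3.7 is a form of Gromov's open-dense orbit theorem [17]. The steps particular to this paper are the control of the non-semisimple part of the Galois group (Lemma 3.2 and Proposition 3.5), and the proof that the period map of a minimal mixed Hodge envelope is submersive (Section 3.3).

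**Remark 1.2.** The classification is up to isogeny. Infinite-dimensional $\mathcal D$-groupoids are not treated.

## 2 Preliminaries

All varieties are complex. We refer to [3, Section 2] for $\mathcal D$-groupoids and parallelisms.

### 2.1 Correspondences

Let $X$ be an irreducible variety and $\mathbb K$ an algebraic closure of $\mathbb C(X)$. A *model* is a smooth quasi-projective variety whose function field is a finite extension of $\mathbb C(X)$ inside $\mathbb K$. We replace $X$ by a model whenever convenient.

An element $\sigma\in\operatorname{Aut}(\mathbb K/\mathbb C)$ gives a model $Z$ with two dominant generically finite maps $p_1,p_2\colon Z\to X$, induced by the inclusion and by $\sigma$. The closure of the image of $Z$ in $X\times X$ is the *graph* of $\sigma$. Every irreducible correspondence with dominant generically finite projections is such a graph.

A subgroup $\Sigma\subset\operatorname{Aut}(\mathbb K/\mathbb C)$ is *transitive* if its fixed field is $\mathbb C$. Its subgroups of finite index are then transitive.

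**Lemma 2.1.** *If $\Sigma$ contains $\operatorname{Gal}(\mathbb K/\mathbb C(X))$, it is transitive if and only if the union of its graphs is Zariski dense in $X\times X$.*

*Proof.* A fixed function $h$ lies in $\mathbb C(X)$ and satisfies $h(x)=h(y)$ on each graph. So density implies transitivity.

Conversely, the closure $R$ of the union of the graphs is stable under composition with each graph. Hence the Chow coordinates of its general fibre $R_x$ are fixed by $\Sigma$, and so are constant. Since $x\in R_x$, we get $R_x=X$. ∎

### 2.2 Adapted frames and algebraic solutions

Let $\mathcal G$ be an irreducible, transitive, finite-dimensional $\mathcal D$-groupoid on $M$, with Lie algebra $\mathfrak g$. Its bundle of adapted frames $P=R_{\mathcal G}M$ is an irreducible principal bundle under the isotropy group $H$. It carries a canonical $\mathfrak g$-parallelism $\omega$, with $d\omega+\frac12[\omega,\omega]=0$ [3, Sections 2.2 and 3.2].

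One has $\mathcal G=(P\times P)/H$ generically. The local solutions of $\mathcal G$ are the maps induced by the local symmetries of $\omega$. A solution is *algebraic* if its graph lies in an algebraic correspondence.

By Lemma 2.1 for $X=P$, the algebraic solutions are Zariski dense in $\mathcal G$ if and only if the group
$$\Sigma_\omega=\{\sigma\in\operatorname{Aut}(\mathbb K/\mathbb C)\mid\sigma^*\omega=\omega\}$$
is transitive. This depends only on the isogeny class of $(P,\omega)$.

### 2.3 Picard–Vessiot theory over $\mathbb K$

A *connection* is a finite-dimensional $\mathbb K$-vector space $\mathcal V$ with a flat connection. It is defined on some model. Its Galois group $U$ is connected, and the representations of $U$ form the tensor category $\langle\mathcal V\rangle$. The adjoint representation corresponds to a connection $\mathfrak{gal}(\mathcal V)\subset\operatorname{End}\mathcal V$. This is the Lie algebra of tensor automorphisms of the forgetful functor, so it depends functorially on $\langle\mathcal V\rangle$ alone.

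Rank one connections form a uniquely divisible group. Thus an irreducible connection is uniquely $L\otimes\mathcal V_0$, with $L$ of rank one and $\mathcal V_0$ of semisimple Galois group.

We use the Riemann–Hilbert correspondence for regular singular connections [15]. We also use *generic base change* [2]: over a dense open subset of the base of a smooth map, the relative de Rham cohomology of a connection is a connection of finite rank and commutes with passage to fibres.

Let $\pi\colon X\to B$ have connected general fibres. In the Picard–Vessiot field of $\mathcal V$, consider the elements killed by the derivations along the fibres. Together with $\mathbb K$, they generate a differential subfield stable under $U$. It corresponds to a normal subgroup $U^v\subset U$, which is the connected Galois group of $\mathcal V$ on a very general fibre. The representations of $U/U^v$ are the objects of $\langle\mathcal V\rangle$ that are pulled back from $\overline{\mathbb C(B)}$.

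### 2.4 Varieties of mixed Shimura type

By a *variation* we mean an admissible graded-polarizable variation of mixed Hodge structure over $\mathbb Z$. After a finite étale cover, its monodromy group $\Gamma$ is neat and has connected Zariski closure $\mathbf M$ over $\mathbb Q$. The following facts are due to Deligne and André [1, 15]; see also [4].

**(V1)** The radical of $\mathbf M$ is the unipotent group $W_{-1}\mathbf M$. The group $\mathbf M$ is normal in the generic Mumford–Tate group, whose rational representations again give variations. In particular $\mathfrak m=\operatorname{Lie}\mathbf M$ is a variation.

**(V2)** The lifted period map $\Phi$ takes values in one orbit $\mathcal D$ of $\mathbf M(\mathbb R)^+W_{-1}\mathbf M(\mathbb C)$. This orbit is open in an orbit $\check{\mathcal D}$ of $\mathbf M(\mathbb C)$. The stabilizer of $z\in\mathcal D$ has Lie algebra $F^0_z\mathfrak m$. The variety $\check{\mathcal D}$ is a bundle of affine spaces over a flag variety, hence simply connected.

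**(V3)** $\Phi$ is an algebraic section of the regular singular flat bundle with fibre $\check{\mathcal D}$. Its differential takes values in $F^{-1}\mathfrak m/F^0\mathfrak m$.

**Definition 2.2.** The domain $\mathcal D$ is *of mixed Shimura type* if $F^{-1}\mathfrak m=\mathfrak m_{\mathbb C}$. Equivalently, the Hodge types of $\mathfrak m$ are among
$$(-1,1),\ (0,0),\ (1,-1),\ (-1,0),\ (0,-1),\ (-1,-1).$$
For a neat arithmetic group $\Gamma\subset\mathbf M(\mathbb Q)\cap\mathbf M(\mathbb R)^+$, we then call $S=\Gamma\backslash\mathcal D$ a *variety of mixed Shimura type*. An *automorphic connection* on $S$ is the regular singular connection given by an algebraic representation of $\mathbf M_{\mathbb C}$.

Such an $S$ is quasi-projective and carries a tautological variation. Period maps to $S$ and weakly special subvarieties of $S$ are algebraic [4, 5, 24]. Examples are points, semi-abelian varieties, Shimura varieties and Kuga fibre varieties.

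An automorphism $\alpha$ of $\check{\mathcal D}$ is *affine* if it is equivariant for an automorphism $\phi$ of $\mathfrak m_{\mathbb C}$. The affine automorphisms form a linear algebraic group $\operatorname{Aff}$. It is a quotient of $\widetilde{\mathbf M}_{\mathbb C}\rtimes\operatorname{Aut}(\mathfrak m_{\mathbb C},F^0_o\mathfrak m)$, where $\widetilde{\mathbf M}$ is the simply connected cover and $o\in\mathcal D$.

**Definition 2.3.** An affine map $\alpha$ is a *Hecke transformation* if it preserves $\mathcal D$ and $\phi$ can be chosen to be an isomorphism of rational mixed Hodge structures $\mathfrak m_z\to\mathfrak m_{\alpha z}$ for $z\in\mathcal D$.

The graph of such an $\alpha$ is weakly special, so it defines an algebraic *Hecke correspondence* on $S$. Examples are the elements of $\mathbf M(\mathbb Q)^+=\mathbf M(\mathbb Q)\cap\mathbf M(\mathbb R)^+$, and the translations and isogenies of a semi-abelian variety.

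### 2.5 Three results from Hodge theory

Here $X$ is smooth and quasi-projective.

**Theorem 2.4** (T. Mochizuki [23, Chapters 7 and 16]). *An irreducible flat algebraic bundle on $X$ has a wild pluri-harmonic metric with purely imaginary residues that induces its algebraic structure. This metric is unique up to a scalar and is compatible with dominant generically finite pullback.*

*Write $\nabla=D+\theta+\theta^\dagger$. The eigenvalues of $\theta$ are closed algebraic $1$-forms. Along a boundary divisor of a good compactification they are, modulo logarithmic forms, half the differentials of the irregular values.*

In particular, the metric is tame for a regular singular connection. Moreover, an irreducible local system has, up to scalar, at most one tame pluri-harmonic metric with nilpotent $\theta$.

**Theorem 2.5** ([18] in the compact case; [9, 10, 16]). *Let $k$ be a non-archimedean local field and $\tau\colon\pi_1(X)\to\mathrm{GL}_N(k)$ a semisimple representation. The equivariant pluriharmonic map to the building defines a finite set of closed algebraic $1$-forms. This set depends only on the isomorphism class of $\tau$, and is compatible with dominant generically finite pullback. If these forms vanish on a smooth connected closed subvariety $Y$, then $\tau(\pi_1(Y))$ is bounded.*

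**Theorem 2.6** (Hain [19], D'Addezio–Esnault [14]). *Suppose that every simple constituent of a complex local system on $X$ is a summand of a complexified polarizable $\mathbb Z$-variation of Hodge structure. Then the local system is a subquotient of a complexified variation.*

The references use rational coefficients, and the variation is built from universal extensions, which introduce no new simple constituents. The complex case follows. Indeed, since $\pi_1(X)$ is finitely generated, such a local system is spanned by a finite-dimensional rational sub-local system. Also, a rational local system whose constituents contain invariant lattices contains one itself.

## 3 Connections with many algebraic symmetries

Fix a transitive group $\Sigma$. A form, or an isomorphism class of connections, is called *invariant* if a subgroup of finite index of $\Sigma$ fixes it. A local system $\tau$ is *invariant* if, for each $\sigma$ in such a subgroup, $p_1^*\tau$ and $p_2^*\tau$ have the same character on a suitable model $Z$. Constituents of invariant connections are invariant.

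### 3.1 The commutative quotient

**Lemma 3.1.** *After passing to a model and to a subgroup of finite index, there is a dominant map $a\colon X\to A$ to a connected commutative algebraic group with two properties:*

1. *$\Sigma$ acts on $A$ through a Zariski dense group of translations;*
2. *every invariant closed $1$-form vanishes along the fibres of $a$.*

*Proof.* Let $b\colon X\to A'$ be a map to a commutative algebraic group such that $bp_2-bp_1$ is constant for each $\sigma$. Let $A''$ be the Zariski closure of the group formed by these constants. It preserves $\overline{b(X)}$, and the map $X\to A'/A''$ is constant by transitivity. So $\overline{b(X)}$ is a coset of $A''$.

Choose $a$ satisfying (1), for some model and some subgroup of finite index, with $\dim A$ maximal. Let $\eta$ be an invariant closed form, regular on an affine model. The quasi-Albanese map lifts to the universal vector extension, whose invariant forms represent all of $H^1(X,\mathbb C)$. Adding a factor $\mathbb G_a$ for the exact part, we can write $\eta=b^*\ell$, with $b\colon X\to A'$ and $\ell$ translation invariant. Divide $A'$ by the largest connected algebraic subgroup on which $\ell$ vanishes.

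If $\sigma$ fixes $\eta$, then $bp_2-bp_1$ pulls $\ell$ back to zero. The differences of its values generate a connected algebraic subgroup on which $\ell$ vanishes. So this map is constant. By the first paragraph, $(a,b)$ is dominant onto a coset. By maximality, $b$ is algebraic over $a$, which gives (2). ∎

Let $\pi\colon X\to B$ be the fibration with connected fibres determined by $a$. We shrink models so that $\pi$ is topologically locally trivial. The image $\Delta$ of the fundamental group of a fibre is normal in $\pi_1(X)$.

**Lemma 3.2.** *If $\mathcal V$ is invariant, with Galois group $U$, then $U/U^v$ is nilpotent.*

*Proof.* We may assume that $\Sigma$ fixes the class of $\mathcal V$. The representations of $U/U^v$ form a $\Sigma$-stable category of connections over $\overline{\mathbb C(A)}$. Enlarge it by its Galois conjugates over $\mathbb C(A)$. It remains finitely generated and $\Sigma$-stable, and its Galois group $U_1$ surjects onto $U/U^v$.

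By functoriality, the adjoint connection $\mathcal L$ of this category descends to $\mathbb C(A)$. It satisfies $t^*\mathcal L\cong\mathcal L$ for a dense set of translations $t$. Its singular divisor is stable under these translations, hence empty. So $\mathcal L$ extends to a flat bundle on $A$.

Let $m\colon A\times A\to A$ be the sum. Apply generic base change to $\mathcal Hom(\mathrm{pr}_1^*\mathcal L,m^*\mathcal L)$ along $\mathrm{pr}_2$. We obtain a connection $\mathcal H$ on a dense open set $A^0$, whose fibre at $t$ is $\operatorname{Hom}_\nabla(\mathcal L,t^*\mathcal L)$. The evaluation map
$$\mathcal L\boxtimes\mathcal H\longrightarrow m^*\mathcal L$$
is horizontal and is surjective along some slice $A\times\{t\}$. So it is surjective.

It follows that the Galois groups of the two slices through a point commute inside the Galois group of $m^*\mathcal L$. Each of them is the whole Galois group of $\mathcal L$. Thus $\operatorname{Ad}U_1$ is commutative, and $U_1$ is nilpotent. ∎

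### 3.2 Irreducible connections and the central torus

**Lemma 3.3.**

(a) *If $\mathcal V$ is irreducible and invariant, its Higgs field is nilpotent along the fibres of $\pi$, and $\mathcal V$ is regular singular on a general fibre.*

(b) *If $\tau$ is an invariant complex local system, the traces of $\tau(\Delta)$ are algebraic integers.*

*Proof.* (a) By uniqueness in Theorem 2.4, a subgroup of finite index of $\Sigma$ permutes the eigenvalues of $\theta$. By Lemma 3.1 they vanish along the fibres. A general fibre meets only the boundary divisors that dominate the base, and it meets them transversally. A nonzero irregular value along such a divisor would give an eigenvalue with a non-logarithmic pole on the fibre. So there is none.

(b) The representation is defined over a finitely generated field. Suppose that a trace on $\Delta$ is not an algebraic integer. Then this field embeds in a non-archimedean local field so that the trace has absolute value greater than $1$. The semisimplification over this local field is invariant. So its forms from Theorem 2.5 are invariant, and they vanish along the fibres. It is therefore bounded on $\Delta$, a contradiction. ∎

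**Proposition 3.4.** *Let $\mathcal V$ be irreducible and invariant, of rank $N$.*

(a) *If $N=1$, then $\mathcal V$ is pulled back from $\overline{\mathbb C(B)}$.*

(b) *If its Galois group is semisimple, then $\mathcal V$ is regular singular, and on some model it is a summand of a polarizable $\mathbb Z$-variation of Hodge structure.*

*Proof.* Let $\rho$ be the monodromy, on a model where the Galois group is connected. For $\iota\in\operatorname{Aut}(\mathbb C)$, the regular singular connection with monodromy $\iota\rho$ is invariant.

(a) By Lemma 3.3, the values of $\rho$ on $\Delta$ are algebraic integers, and every $\iota\rho$ is unitary on $\Delta$. By Kronecker's theorem they are roots of unity. As $\mathcal V$ is regular singular on the fibres, $U^v$ is trivial.

(b) By Lemma 3.2, $U^v=U$. By Lemma 3.3(a), $\rho(\Delta)$ is then Zariski dense in $U$. In particular $\rho|_\Delta$ is irreducible.

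*Regularity.* Let $\mathcal V'$ be the regular singular connection with monodromy $\rho$. It is isomorphic to $\mathcal V$ on general fibres. By Schur's lemma and generic base change, $\mathcal V'\cong\mathcal V\otimes L$ with $L$ of rank one. Both determinants are trivial, so $L$ is trivial over $\mathbb K$.

*Integrality.* The traces of $\rho(\Delta)$ are integers of a number field, by Lemma 3.3(b). Hence the ring $\mathbb Z[\rho(\Delta)]$ is a finitely generated $\mathbb Z$-module [7], and it spans the matrix algebra over $\mathbb C$. Each $\rho(\gamma)$, $\gamma\in\pi_1(X)$, normalizes this ring. So the ratios of the eigenvalues of $\rho(\gamma)$ are algebraic integers. Since $\det\rho=1$, the eigenvalues are algebraic integers too. Thus $\rho$ is defined over the ring of integers of a number field [7].

*Hodge structure.* For $|t|=1$, let $\rho_t$ be the monodromy of the flat connection $D+t\theta+\bar t\theta^\dagger$. It is invariant, because the harmonic bundle is. Its traces on $\Delta$ are continuous in $t$ and are algebraic integers, so they are constant.

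Hence $\rho_t|_\Delta\cong\rho|_\Delta$, and $\rho_t\cong\rho\otimes\chi_t$ for a character $\chi_t$. As $\operatorname{tr}\theta=0$, we have $\chi_t^N=1$. There are finitely many such characters, so continuity gives $\rho_t\cong\rho$.

Choose a flat isomorphism of determinant $1$. On each fibre, the metric is tame and pluri-harmonic with nilpotent Higgs field for both connections. By uniqueness, the isomorphism is an isometry on each fibre, hence everywhere. It therefore carries $\theta$ to $t\theta$. By [27, Lemma 4.1], $\rho$ underlies a polarized complex variation of Hodge structure.

The same argument applies to each $\iota\rho$. An integral local system whose conjugates all have this property is a summand of a polarizable $\mathbb Z$-variation of Hodge structure [27, proof of Theorem 5]. ∎

**Proposition 3.5.** *Let $\mathcal V$ be invariant, and let $T$ be a maximal torus of the radical of its Galois group $U$. Then $T$ is central. Consequently $\mathcal V\cong\bigoplus L_i\otimes\mathcal V_i$, where the $L_i$ have rank one and the Galois group of $\bigoplus\mathcal V_i$ has unipotent radical.*

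*Proof.* Write $U=U_u\rtimes R$, with $R$ reductive and $T$ its connected center. Suppose that $T$ is not central. Then it acts by a nontrivial character on some irreducible quotient $\mathfrak b$ of $U_u/[U_u,U_u]$. The affine action of $\mathfrak b\rtimes R$ on $\mathfrak b$ gives an extension in $\langle\mathcal V\rangle$,
$$0\to L\otimes\mathcal B_0\to\mathcal E\to\mathbb K\to0 .$$
Here $L$ is nontrivial of rank one, and $\mathcal B_0$ is irreducible with semisimple Galois group.

The connection $L\otimes\mathcal B_0$ is a constituent of $\mathfrak{gal}(\mathcal V)$, so $L$ and $\mathcal B_0$ are invariant. By Proposition 3.4, on a suitable model $L$ comes from $B$ and $\mathcal B_0$ is a summand of a variation.

We have $[T,\mathfrak b]=\mathfrak b$, and $U/U^v$ is nilpotent. So the image of $U^v$ contains the translation group $\mathfrak b$, and $\mathcal E$ does not split on a very general fibre. Its class therefore gives a nonzero horizontal section of $L\otimes\mathcal H^1$, where $\mathcal H^1$ is the Gauss–Manin connection of $\mathcal B_0$ along $\pi$.

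This connection is regular singular, and is generically a summand of a variation [25]. By (V1), its rank one subconnections have finite monodromy. Thus $L$ is trivial over $\mathbb K$, a contradiction.

Now decompose $\mathcal V$ according to the weights of $T$. Twist each summand by the root of its determinant that makes this determinant trivial. Characters of $U$ are determined by their restrictions to $T$. So all constituents of the twisted summands have trivial determinant, which proves the last assertion. ∎

### 3.3 Homogeneity of the period map

Let $\mathcal W$ be a connection whose class is fixed by $\Sigma$ and whose Galois group has unipotent radical. By Proposition 3.4 it is regular singular. By Theorem 2.6 it belongs to $\langle\mathbb V_{\mathbb C}\rangle$ for some variation $\mathbb V$ on some model. Call such a $\mathbb V$ an *envelope* of $\mathcal W$.

Choose an envelope with $\dim\mathbf M$ minimal, and let $\Phi$ be its period map.

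**Proposition 3.6.** *For each $\sigma\in\Sigma$ and each choice of branches, $\Phi\circ p_2=\alpha_\sigma\circ\Phi\circ p_1$ for some $\alpha_\sigma\in\operatorname{Aff}$. This map preserves $\mathcal D$ and is equivariant for an isomorphism of rational mixed Hodge structures on $\mathfrak m$.*

*Proof.* Both $p_1^*\mathbb V$ and $p_2^*\mathbb V$ are envelopes of $\mathcal W$. Let $\mathbf M'\subset\mathbf M\times\mathbf M$ be the connected monodromy group of their sum. Let $\mathbf N_1,\mathbf N_2$ be the kernels of its two projections.

These kernels act trivially on $\mathcal W$, and they are normal in the generic Mumford–Tate group of the sum. A faithful representation of the quotient of that group by $\mathbf N_1\mathbf N_2$ is therefore an envelope, with monodromy group $\mathbf M'/\mathbf N_1\mathbf N_2$. By minimality, $\mathbf N_1$ and $\mathbf N_2$ are finite.

So the two projections $\mathfrak m'\to\mathfrak m$ are isomorphisms of variations. By (V2), the map $(\Phi p_1,\Phi p_2)$ takes values in one orbit $\check{\mathcal D}'$ of $\mathbf M'(\mathbb C)$. Both projections $\check{\mathcal D}'\to\check{\mathcal D}$ are coverings, hence isomorphisms, and they carry $\mathcal D'$ onto $\mathcal D$. Thus $\check{\mathcal D}'$ is the graph of the required $\alpha_\sigma$. ∎

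**Lemma 3.7.** *Let an algebraic group $E$ act on a smooth variety $Y$. Let $\Psi\colon\widetilde X\to Y$ be the multivalued map given by an algebraic section of a flat algebraic bundle with fibre $Y$ and structure group $E$. Suppose that for each $\sigma\in\Sigma$, suitable branches satisfy $\Psi p_2=e_\sigma\Psi p_1$ with $e_\sigma\in E$.*

*Let $N$ be the germ of the image of $\Psi$ at a very general point. Let $\mathfrak k\subset\operatorname{Lie}E$ be the subalgebra of vector fields tangent to $N$. Then $\mathfrak k$ is transitive on $N$ and is normalized by the monodromy.*

*Proof.* The $r$-jet of the image of $\Psi$ is computed algebraically from the section and the connection. So it defines an $E$-equivariant rational map from the principal bundle to the variety of $r$-jets of submanifolds of $Y$.

A rational $E$-invariant function on the closure of the image of this map gives a function on $X$ fixed by $\Sigma$. It is therefore constant. By Rosenlicht's theorem, this closure has a dense $E$-orbit. Take a point whose jets lie in these orbits for all $r$, and let $z\in N$ be its image.

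Let $v\in T_zN$. Consider the elements $\xi\in\operatorname{Lie}E$ with $\xi(z)=v$ whose $r$-th prolongation is tangent, at $j^r_zN$, to the prolongation of $N$. They form a nonempty affine subspace. These subspaces decrease with $r$, so they have a common element. That element is tangent to $N$ to infinite order at $z$, hence is tangent to $N$. This proves transitivity.

By analytic continuation, $\mathfrak k$ is also the algebra of vector fields tangent to any other germ of $\Psi(\widetilde X)$ of maximal rank. So the monodromy normalizes it. ∎

**Lemma 3.8.** *Let $\mathfrak k\subset\operatorname{Lie}\operatorname{Aff}$ be a subalgebra normalized by $\Gamma$, with a local orbit that is Zariski dense in $\check{\mathcal D}$. Then $\mathfrak k$ is transitive at every point of $\check{\mathcal D}$.*

*Proof.* The connected algebraic hull $E$ of $\mathfrak k$ has an open orbit and is normalized by $\mathbf M(\mathbb C)$. That orbit is then stable under $\mathbf M(\mathbb C)$, so it is all of $\check{\mathcal D}$. By Chevalley's theorem, $\mathfrak k$ contains the derived algebra of $\mathfrak e=\operatorname{Lie}E$.

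Suppose that $\mathfrak k+\mathfrak e_z\ne\mathfrak e$ at some point $z$. A nonzero linear form vanishing on $\mathfrak k+\mathfrak e_z$ is a character of $\mathfrak e$. It defines a nonzero closed regular $1$-form on $\check{\mathcal D}$ that vanishes on $\mathfrak k$.

Since $\check{\mathcal D}$ is simply connected, this form is $dh$ for a regular function $h$. The function $h$ is constant on a Zariski dense local orbit, hence constant. This is a contradiction. ∎

We can now prove the linear theorem.

**Theorem 3.9.** *Let $\mathcal V$ be a flat connection on $X$, with arbitrary singularities. Suppose that the group $\Sigma$ of automorphisms of $\mathbb K$ preserving its isomorphism class is transitive. Then, on a suitable model, there are a variety $S$ of mixed Shimura type, a dominant morphism $\Phi\colon X\to S$, automorphic connections $\mathcal W_i$ and rank one connections $L_i$ such that*
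$$\mathcal V\cong\bigoplus_iL_i\otimes\Phi^*\mathcal W_i .$$
*Each element of $\Sigma$ covers a Hecke correspondence of $S$. If the Galois group of $\mathcal V$ has unipotent radical, the $L_i$ may be omitted.*

*Conversely, the pullback of an automorphic connection by a dominant map is preserved by a transitive group.*

*Proof.* Decompose $\mathcal V$ by Proposition 3.5. The decomposition is canonical, so the class of $\mathcal W=\bigoplus\mathcal V_i$ is fixed by $\Sigma$. Take a minimal envelope of $\mathcal W$.

By (V3) and Proposition 3.6, Lemma 3.7 applies to its period map. So the germ $N$ of the period image is a local orbit of an algebra $\mathfrak k$ normalized by $\Gamma$. The Zariski closure of $N$ contains $\Phi(\widetilde X)$ and is stable under $\Gamma$. It is therefore $\check{\mathcal D}$. By Lemma 3.8, $N$ is open, so $\Phi$ is generically submersive.

Griffiths transversality now forces $F^{-1}\mathfrak m=\mathfrak m_{\mathbb C}$. Thus $\mathcal D$ is of mixed Shimura type, and the period map to an arithmetic quotient of $\mathcal D$ is algebraic and dominant. Dominance shows that the monodromy $\Gamma$ has finite index in the arithmetic group. So we may take $S=\Gamma\backslash\mathcal D$. Each $\mathcal V_i$ comes from a representation of $\mathbf M_{\mathbb C}$, and each $\alpha_\sigma$ is a Hecke transformation.

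For the converse, the correspondences given by $\mathbf M(\mathbb Q)^+$ preserve every automorphic connection. This group is dense in $\mathbf M(\mathbb R)^+$. So a function on $S$ fixed by these correspondences is killed by $\mathfrak m_{\mathbb C}$, and is constant. Their lifts to $\mathbb K$, together with $\operatorname{Aut}(\mathbb K/\mathbb C(S))$, generate a transitive group. ∎

## 4 Algebraic solutions of $\mathcal D$-groupoid equations

### 4.1 The model example: automorphic parallelisms

Let $S=\Gamma\backslash\mathcal D$ be of mixed Shimura type, and let $\mathbf M_{\mathbb C}\to\widehat G$ be a homomorphism to a linear algebraic group. The flat principal bundle
$$\mathcal Q=\Gamma\backslash(\mathcal D\times\widehat G)$$
has a regular singular algebraic structure, with algebraic connection form $g^{-1}dg$.

Let $G\subset\operatorname{Aff}\times\widehat G$ be a connected complex Lie subgroup, not necessarily closed. Assume that it contains $\Gamma$, that it is transitive on $\check{\mathcal D}$, and that its Lie algebra projects injectively to that of $\widehat G$. Fix $o\in\mathcal D$ and put
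$$\Omega=\{g\in G\mid g\cdot o\in\mathcal D\}.$$
The map $g\mapsto(g\cdot o,g)$ sends $\Gamma\backslash\Omega$ to $\mathcal Q$.

**Definition 4.1.** Suppose that this map identifies $\Gamma\backslash\Omega$ with an algebraic principal subbundle of $\mathcal Q$. Then $\Gamma\backslash\Omega$, with the Maurer–Cartan form of $G$, is an *automorphic parallelism*. Its *Hecke group* $\Lambda$ consists of the elements of $G$ that commensurate $\Gamma$ and act on $\check{\mathcal D}$ as Hecke transformations.

**Proposition 4.2.**

(a) *The elements of $\Lambda$ induce algebraic symmetries of $\Gamma\backslash\Omega$.*

(b) *Suppose that $G=\widehat G$ contains $\mathbf M_{\mathbb C}$ as a normal subgroup and acts algebraically on $\check{\mathcal D}$. Then $\Gamma\backslash\Omega$ is an automorphic parallelism. If $\Lambda$ is Zariski dense in $G$, it has no nonconstant invariant rational function on $\Gamma\backslash\Omega$. This holds in particular for $G=\mathbf M_{\mathbb C}$.*

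*Proof.* (a) An element of $\Lambda$ gives an algebraic correspondence on $S$, and a flat isomorphism between the two pullbacks of $\mathcal Q$ to it. This isomorphism is algebraic, by regularity, and it preserves the subbundle.

(b) The subbundle is the locus $g^{-1}z=o$, which is algebraic by (V3). An invariant rational function lifts to a function on $\Omega$ fixed by $\mathbf M(\mathbb Q)^+$, hence killed by $\mathfrak m_{\mathbb C}$. So it comes from a function on $G/\mathbf M_{\mathbb C}$. That function is rational, because each fibre of $\Gamma\backslash\Omega\to S$ maps onto this quotient. It is constant by density of $\Lambda$. ∎

**Example 4.3.** When $S$ is a point, we obtain linear algebraic groups. For $S=\mathbb G_m^n$ and $G=\mathrm{GL}_n\ltimes\mathbb C^n$, the Hecke group consists of the monomial correspondences. For the Jacobi group $\mathbf M=\mathrm{SL}_2\ltimes\mathrm{Heis}_3$, the variety $S$ is a theta $\mathbb G_m$-bundle over a universal elliptic curve. Its Hecke group expresses the transformation theory of theta functions.

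### 4.2 The classification

**Theorem 4.4.** *Let $\mathcal G$ be an irreducible, transitive, finite-dimensional $\mathcal D$-groupoid, with arbitrary Lie algebra. The following statements are equivalent:*

(a) *The algebraic solutions of $\mathcal G$ are Zariski dense.*

(b) *The canonical parallelism of $R_{\mathcal G}M$ is isogenous to an automorphic parallelism $\Gamma\backslash\Omega$ whose Hecke group $\Lambda$ has no nonconstant invariant rational function.*

*In this case $\Gamma\backslash\Omega$ can be chosen so that the algebraic solutions of $\mathcal G$ are exactly those induced by $\Lambda$.*

*Proof.* Statement (b) implies (a) by Proposition 4.2(a) and Section 2.2. Assume (a). Put $X=R_{\mathcal G}M$ and $\Sigma=\Sigma_\omega$.

*Step 1. A connection without torus.* By Ado's theorem, $\mathfrak g$ has a faithful representation $W$ in which its center acts nilpotently. Let $\widehat G\subset\mathrm{GL}(W)$ be the connected algebraic hull of $\mathfrak g$. The connection $d+\omega$ on $W\otimes\mathbb K$ is preserved by $\Sigma$.

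Its Galois Lie algebra $\mathfrak{gal}\subset\operatorname{End}(W)\otimes\mathbb K$ is $\Sigma$-stable, hence defined over $\mathbb C$. Being horizontal, it is normalized by $\mathfrak g$. So the Galois group $U$ is normal in $\widehat G$.

By Proposition 3.5, the maximal torus $T$ of the radical of $U$ is central in $U$. It is then normal in the connected group $\widehat G$, hence central in $\widehat G$. An element of $\mathfrak g\cap\operatorname{Lie}T$ is both semisimple and nilpotent, so it is zero.

Replace $\widehat G$ by $\widehat G/T$, and $W$ by a faithful representation of this quotient. Now $\mathfrak g\subset\operatorname{Lie}\widehat G$, and the Galois group has unipotent radical.

*Step 2. The map to $\mathcal Q$.* Theorem 3.9 gives, on a model, a dominant map $\Phi\colon X\to S$. It also gives a homomorphism $\mathbf M_{\mathbb C}\to\widehat G$ inducing the monodromy of a solution $Y\colon\widetilde X\to\widehat G$ of $dY=Y\omega$.

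The map $\Psi=(\Phi,Y)$ descends to $\psi\colon X\to\mathcal Q$. It is algebraic because $d+\omega$ is regular singular. It satisfies $\psi^*(g^{-1}dg)=\omega$, so it is an immersion.

*Step 3. The group $G$.* For $\sigma\in\Sigma$ we have $Yp_2=g_\sigma Yp_1$ with $g_\sigma\in\widehat G$. So Lemma 3.7 applies to $\Psi$, with $E=\operatorname{Aff}\times\widehat G$. Normalize $\Psi$ so that its value at the very general point is $(o,1)$, and let $\mathfrak k$ be the resulting algebra.

The image of $Y$ is locally the subgroup with Lie algebra $\mathfrak g$. So $\mathfrak k$ projects onto $\mathfrak g$. An element $(\xi,0)$ of the kernel vanishes on the image of $\Psi$, because $Y$ is an immersion. Since $\Phi$ has open image, $\xi=0$. Thus $\mathfrak k\cong\mathfrak g$.

Let $G$ be the connected Lie subgroup with Lie algebra $\mathfrak k$. By Lemma 3.8, it is transitive on $\check{\mathcal D}$. Let $\delta\colon\widetilde X\to G$ be the developing map of $\omega$, equal to $1$ at the base point. Then $\Psi=\delta\cdot(o,1)$, locally and hence everywhere. Comparing the monodromy of the two sides shows that $\Gamma\subset G$.

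*Step 4. Algebraicity.* The stabilizer $G_o$ is connected, because $\check{\mathcal D}$ is simply connected. The kernel of $G\to\widehat G$ is discrete, hence central. An element of this kernel that fixes $o$ acts trivially on $\check{\mathcal D}$, and so is trivial. Therefore $G_o$ embeds in $\widehat G$.

A component of a general fibre of $\Phi$ has dimension $\dim G_o$. The map $\psi$ sends it to a constructible set of the same dimension inside a coset of $G_o$. So $G_o$ is an algebraic subgroup of $\widehat G$.

It follows that $\Gamma\backslash\Omega$ is a closed connected analytic subbundle of $\mathcal Q$. It contains the Zariski closure of $\psi(X)$, which has the same dimension, so the two are equal. Thus $\Gamma\backslash\Omega$ is an automorphic parallelism, and $\psi$ is an isogeny onto it.

*Step 5. The algebraic solutions.* A branch of $\sigma\in\Sigma$ preserves $\omega$, so it is left translation by some $g\in G$. The action of $g$ on $\check{\mathcal D}$ agrees with $\alpha_\sigma$ on an open set, and so is a Hecke transformation. Moreover, $g$ conjugates the monodromy group along $p_1$ to that along $p_2$. Both have finite index in $\Gamma$. So $g\in\Lambda$.

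With Proposition 4.2(a), this proves the last assertion. The transitivity of $\Sigma$ then gives (b). ∎

**Example 4.5.** One cannot require $G$ to be algebraic. On $\mathbb G_m\times\mathbb A^1\times\mathbb G_m$, with coordinates $(z,h,w)$, put
$$\omega_0=\frac{dz}z,\qquad\omega_1=\frac{dh}z,\qquad\omega_2=\frac1z\Big(\frac{dw}w+h\frac{dz}z\Big).$$
Then $d\omega_1=-\omega_0\wedge\omega_1$ and $d\omega_2=-\omega_0\wedge(\omega_1+\omega_2)$. The Lie algebra is $\mathbb C\ltimes\mathbb C^2$, where $\mathbb C$ acts by a Jordan block of eigenvalue $1$. It is not algebraic. Yet the symmetries
$$(z,h,w)\mapsto(cz,\ ch+b,\ \lambda w^cz^{-b}),\qquad c\in\mathbb Q^\times,\ b\in\mathbb Q,\ \lambda\in\mathbb C^\times,$$
are algebraic and Zariski dense.

### 4.3 Obstructions, orbit closures and minimality

**Corollary 4.6.** *Suppose that $\mathcal G$ satisfies the conditions of Theorem 4.4. Then $\nabla^{\operatorname{Lie}(\mathcal G)}$ is regular singular with quasi-unipotent local monodromy, and its Galois group has unipotent radical.*

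*Proof.* Its pullback to $R_{\mathcal G}M$ is $d+\operatorname{ad}\omega$ [3, Section 3.2]. This comes from a representation of $\widehat G$, so it is the pullback of an automorphic connection. The three properties hold for automorphic connections, and they descend along dominant maps. ∎

The density hypothesis can be dropped if one passes to orbit closures.

**Corollary 4.7.** *Let $(X,\omega)$ be any parallelized variety. Let $I\subset\mathbb C(X)$ be the field of functions fixed by all its algebraic symmetries. Then each component of a very general level set of $I$ is parallelized by a subalgebra of the parallel fields, and is isogenous to an automorphic parallelism.*

*Proof.* The space $\operatorname{Der}(\mathbb K/I)\subset\mathfrak g\otimes\mathbb K$ is $\Sigma_\omega$-stable. So it is spanned by a subspace $\mathfrak g'\subset\mathfrak g\otimes I$. This is a Lie algebra over $I$, and it parallelizes the geometric generic level set.

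Let $\Sigma'\subset\Sigma_\omega$ be the subgroup fixing $\bar I$ pointwise, and let $h\in\mathbb K$ be fixed by $\Sigma'$. The stabilizer of $h$ in $\Sigma_\omega$ also contains $\operatorname{Gal}(\mathbb K/\mathbb C(X)(h))$, whose image in $\operatorname{Gal}(\bar I/I)$ is open. So this stabilizer has finite index, and $h\in\bar I$. Thus $\Sigma'$ is transitive over $\bar I$.

A component of a very general level set is obtained from the geometric generic one through an isomorphism $\bar I\cong\mathbb C$. The proof of Theorem 4.4 uses only the parallelism and the transitive group, so it applies to this component. ∎

Recall from [3] that $\mathcal G$ is *minimal* if each sub-$\mathcal D$-groupoid of smaller dimension is finite over $M$.

**Corollary 4.8.** *Let $\mathcal G$ be irreducible, transitive, finite-dimensional and minimal. Then either it has only finitely many irreducible algebraic solutions, or its bundle of adapted frames is isogenous to an automorphic parallelism.*

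*Proof.* The Zariski closure of the jets of the algebraic solutions is a sub-$\mathcal D$-groupoid. If it is proper, it is finite over $M$ and contains only finitely many graphs. Otherwise Theorem 4.4 applies. ∎

## References

[1] Y. André, Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part, *Compositio Math.* 82 (1992).

[2] Y. André, F. Baldassarri, *De Rham cohomology of differential modules on algebraic varieties*, Progr. Math. 189, Birkhäuser, 2001.

[3] A. Arenas Tirado, D. Blázquez Sanz, G. Casale, Algebraic integrability and minimality of Lie equations for transitive, finite-dimensional, non-commutative Lie pseudogroups, *SIGMA* (2026), 093, arXiv:2602.19885.

[4] B. Bakker, Y. Brunebarbe, B. Klingler, J. Tsimerman, Definability of mixed period maps, *J. Eur. Math. Soc.* 26 (2024).

[5] B. Bakker, Y. Brunebarbe, J. Tsimerman, Quasiprojectivity of images of mixed period maps, *J. Reine Angew. Math.* 804 (2023).

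[6] G. Baldi, B. Klingler, E. Ullmo, On the distribution of the Hodge locus, *Invent. Math.* 235 (2024), arXiv:2107.08838.

[7] H. Bass, Groups of integral representation type, *Pacific J. Math.* 86 (1980).

[8] D. Blázquez-Sanz, G. Casale, Parallelisms & Lie connections, *SIGMA* 13 (2017), 086.

[9] D. Brotbek, G. Daskalopoulos, Y. Deng, C. Mese, Pluriharmonic maps into Euclidean buildings and symmetric differentials, arXiv:2206.11835.

[10] B. Cadorel, Y. Deng, K. Yamanoi, Hyperbolicity and fundamental groups of complex quasi-projective varieties, arXiv:2212.12225.

[11] G. Casale, Enveloppe galoisienne d'une application rationnelle de $\mathbb P^1$, *Publ. Mat.* 50 (2006), arXiv:math/0503424.

[12] L. Clozel, E. Ullmo, Correspondances modulaires et mesures invariantes, *J. Reine Angew. Math.* 558 (2003).

[13] K. Corlette, C. Simpson, On the classification of rank-two representations of quasiprojective fundamental groups, *Compos. Math.* 144 (2008).

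[14] M. D'Addezio, H. Esnault, On the universal extensions in Tannakian categories, *Int. Math. Res. Not.* (2022).

[15] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970; Théorie de Hodge II, *Publ. Math. IHÉS* 40 (1971).

[16] Y. Deng, C. Mese, Existence and unicity of pluriharmonic maps to Euclidean buildings and applications, preprint, 2024.

[17] M. Gromov, Rigid transformations groups, in *Géométrie différentielle*, Travaux en Cours 33, Hermann, 1988.

[18] M. Gromov, R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, *Publ. Math. IHÉS* 76 (1992).

[19] R. Hain, The Hodge de Rham theory of relative Malcev completion, *Ann. Sci. École Norm. Sup.* 31 (1998).

[20] F. Lo Bianco, J. V. Pereira, E. Rousseau, F. Touzet, Rational endomorphisms of codimension one holomorphic foliations, arXiv:2007.12541.

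[21] G. A. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, 1991.

[22] S. Mochizuki, Correspondences on curves, *J. Pure Appl. Algebra* 131 (1998).

[23] T. Mochizuki, *Wild harmonic bundles and wild pure twistor $D$-modules*, Astérisque 340, 2011.

[24] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209, 1990.

[25] M. Saito, Mixed Hodge modules, *Publ. Res. Inst. Math. Sci.* 26 (1990).

[26] R. Schäfke, M. F. Singer, Consistent systems of linear differential and difference equations, *J. Eur. Math. Soc.* 21 (2019).

[27] C. Simpson, Higgs bundles and local systems, *Publ. Math. IHÉS* 75 (1992).
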